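# The charged Penrose inequality for anti-de Sitter black holes in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the sharp Penrose inequality with electric charge for asymptotically hyperbolic spin manifolds of every dimension $n\ge3$, with spherical or toroidal infinity and any number of horizon components. In particular, the mass is at least that of the extremal Reissner–Nordström–AdS black hole of the same charge, which strictly improves the BPS bound. The main tool is a nonlinear version of Witten's argument that is sharp on non-supersymmetric black holes. It covers the whole range above the Hawking–Page transition. The remaining small spherical black holes are treated by reduction to the recent asymptotically flat spacetime Penrose inequality. This reduction needs no spin structure, and it gives the uncharged asymptotically hyperbolic Penrose inequality in all dimensions.

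## 1. Introduction

### Setting

Let $n\ge3$. Let $(Y^{n-1},h)$ be the unit sphere ($\epsilon=1$) or a flat torus ($\epsilon=0$), and let $\omega$ be its volume. A *data set* is a smooth connected oriented Riemannian manifold $(M^n,g)$ with compact, possibly empty, boundary $\Sigma$, together with a vector field $E$, satisfying three conditions.

**Asymptotics.** Outside a compact set, $M=[r_1,\infty)\times Y$, $|E|=O(r^{1-n})$, and, as in [26],
$$g=\frac{dr^2}{r^2+\epsilon}+r^2h_r,\qquad h_r=h+r^{-n}h^{(n)}+o(r^{-n}).$$
The expansion holds in $C^2(Y)$ and may be differentiated once by $r\partial_r$. Write $S_r=\{r\}\times Y$, and let $M_r$ be the region inside $S_r$. The charge $Q=\lim\omega^{-1}\int_{S_r}\langle E,\nu\rangle$ exists.

**Energy condition.**
$$R+n(n-1)\ \ge\ (n-1)(n-2)|E|^2+2(n-1)|\operatorname{div}E|.\tag{1}$$

**Horizon condition.** The mean curvature of $\Sigma$, for the normal pointing into $M$, is nonpositive.

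The mass $m$ is the average over $Y$ of $\mathfrak m=\frac{n}{2(n-1)}\operatorname{tr}_hh^{(n)}$. For $\epsilon=1$ this is the energy in the given chart, and it is the invariant mass in a balanced chart. The mean curvature of $S_r$ satisfies
$$\frac{H}{n-1}=\frac{\sqrt{r^2+\epsilon}}{r}-(\mathfrak m+o(1))\,r^{-n}.\tag{2}$$

Let $A=\omega a^{n-1}$ be the infimum of the areas of hypersurfaces enclosing $\Sigma$. Thus $A=|\Sigma|$ if $\Sigma$ is outer minimizing, and $A=0$ if $\Sigma=\emptyset$.

We call the data *spin* if $M$ has a spin structure which, when $\epsilon=0$, induces on $Y$ the spin structure with parallel spinors. Some such condition is needed for the torus, because the Horowitz–Myers solitons have negative mass. For $n=3$ and $\epsilon=1$, every data set is spin.

The Reissner–Nordström–AdS black hole with horizon radius $r$ and charge $Q$ has mass
$$\mathcal M(r)=\tfrac12\left(r^n+\epsilon r^{n-2}+Q^2r^{2-n}\right).$$
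Let $r_e\ge0$ be the minimum point of $\mathcal M$. It is the radius of the extremal black hole.

### Results

**Theorem 1.** *For a spin data set put $r_*=\max(a,r_e)$. Then*
$$m\ge\mathcal M(r_*)\tag{3}$$
*in each of the following cases:*

1. *$\epsilon=0$;*
2. *$\epsilon=1$ and $r_*^2+Q^2r_*^{4-2n}\ge1$;*
3. *$\epsilon=1$ and $\operatorname{div}E=0$.*

*Moreover, every spin data set satisfies the extremality bound $m\ge\mathcal M(r_e)$.*

Inequality (3) says that a Reissner–Nordström–AdS black hole with parameters $(m,Q)$ exists and has area at least $A$. Every nonextremal model exterior gives equality, so both bounds are sharp.

For $\epsilon=1$ and $Q\ne0$ we have $\mathcal M(r_e)>|Q|$, and $\mathcal M(r_e)$ grows like $|Q|^{n/(n-1)}$. For $n=3$ the extremality bound reads $m\ge r_e+2r_e^3$, where $r_e^2+3r_e^4=Q^2$.

Theorem 1 follows from the next two results. The first says that no data set has lower Gibbs free energy than the dominant static solution. It is a variational form of the Hawking–Page transition [14].

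**Theorem 2.** *For every spin data set and all $\kappa,\Phi\ge0$,*
$$m-\frac{\kappa\,a^{n-1}}{n-1}-\Phi|Q|\ \ge\ \min_{r\ge0}\left[\frac{r^n+(\epsilon-\Phi^2)r^{n-2}}2-\frac{\kappa\,r^{n-1}}{n-1}\right].\tag{4}$$

**Theorem 3.** *Let $\epsilon=1$, $\operatorname{div}E=0$ and $\Sigma\neq\emptyset$. With no spin assumption,*
$$m\ge\tfrac12a^n+\inf_{r\ge a}\tfrac12\left(r^{n-2}+Q^2r^{2-n}\right).$$
*In particular $m\ge\frac12(a^n+a^{n-2})$ in every dimension.*

The proof of Theorem 2 uses only classical elliptic theory. Theorem 3, and hence case 3 of Theorem 1, also uses the main inequalities of the preprints [21, 22], which we state in §5. We do not classify the equality case.

### Previous results

For zero cosmological constant, the Riemannian Penrose inequality is due to Huisken–Ilmanen [16] and Bray [5] for $n=3$, Bray–Lee [6] for $n\le7$, and Bi–Zhu [4] in general. The charged upper bound for the area was proved by Khuri–Weinstein–Yamada [17] for $n=3$. De Lima, Girão, Lozório and Silva [10] formulated it in all dimensions, proved it for a class of graphs, and pointed to its anti-de Sitter counterpart. The asymptotically flat bound was recently proved in general, including a second fundamental form, by OpenAI [21, 22].

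The anti-de Sitter inequality was proposed in [12, 26]. Engelhardt–Horowitz [11] give a holographic argument for it that includes charge. Neves [20] showed that inverse mean curvature flow does not suffice to prove it. The best previous results are these.

* **Without charge,** the inequality was known for certain graphs [8, 9], near Schwarzschild–AdS [1], and for $n=3$ with higher-genus infinity and nonpositive mass [19]. OpenAI [23] recently proved it for $n=3$ with spherical infinity, also beyond time symmetry.
* **With charge,** the general result was the BPS bound $m\ge|Q|$ for spin data; see Raulot [24]. Penrose-type inequalities were known for graphs [7] and in spherical symmetry [18].

To our knowledge, (3) is new in every dimension when $Q\ne0$ or $\epsilon=0$, and for $n\ge4$ when $Q=0$. The extremality bound is new in every dimension.

### Method

Witten's argument [27] and its charged version [13] add to the Lichnerowicz formula the divergence of a vector field that is linear in the spinor bilinears. The resulting bounds are saturated only by supersymmetric data. Herzlich [15] obtained a Penrose-like bound from spinors, with a constant depending on the metric.

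We use a *nonlinear* function of the bilinears, modelled on the black hole. This vector field does not vanish when the spinor vanishes. There it becomes a multiple of a maximal flow through the horizon, and this produces the sharp area term.

### Deduction of Theorem 1

If $Q=0$, then (4) with $\kappa=\Phi=0$ gives $m\ge0$. This covers $r_*=0$, and the extremality bound when $r_e=0$.

Next let $r_0\ge r_e$ be positive, and put $\Phi=|Q|r_0^{2-n}$ and
$$2\kappa=nr_0+(n-2)(\epsilon-\Phi^2)/r_0.\tag{5}$$
Then $\kappa=r_0^{2-n}\mathcal M'(r_0)\ge0$. Suppose $r_0^2+\Phi^2\ge\epsilon$, which is automatic if $r_0=r_e$.

The positive critical points of the bracket in (4) solve a quadratic equation whose larger root is $r_0$. The value of the bracket at $r_0$ is
$$-\frac{m_0}{n-1},\qquad m_0:=\tfrac12r_0^{n-2}(r_0^2+\Phi^2-\epsilon)\ge0.\tag{6}$$
So $r_0$ is a global minimum point, and (4) becomes
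$$m\ge\mathcal M(r_0)+\frac{\kappa}{n-1}\left(a^{n-1}-r_0^{n-1}\right).$$
Taking $r_0=r_e$, where $\kappa=0$, gives the extremality bound. Taking $r_0=r_*$ gives cases 1 and 2.

If $\epsilon=1$ and case 2 fails, then $r_*=a$ and $a^{n-2}>|Q|$. Theorem 3 then gives case 3. ∎

## 2. Two functions of one variable

Sections 2–4 prove Theorem 2. Reversing $E$ if necessary, assume $Q\ge0$.

Both sides of (4) are continuous in $(\kappa,\Phi)$ and nonincreasing in $\kappa$. The right side is nonpositive, and negative for large $\kappa$. It therefore suffices to treat $\kappa,\Phi>0$ for which the minimum is negative. The minimum is then attained at some $r_0>0$ satisfying (5), and it equals (6) with $m_0>0$.

Define constants as follows.

* **Case I** ($\Phi<\epsilon$): $c=\Phi$, $\ \sigma=\sqrt{1-\Phi^2}$, $\ q=0$.
* **Case II** ($\Phi\ge\epsilon$): $c=\epsilon/\Phi$, $\ \sigma=0$, $\ q=r_0^{n-2}\sqrt{\Phi^2-\epsilon}$.

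Put $\bar c=\sqrt{1-c^2}$, and note that $\sigma<1$. Define $G(s)$ and $F(s)$ parametrically by
$$s^2=r^2-2m_0r^{2-n}+q^2r^{4-2n},\qquad G=r-\tfrac{n-2}{n-1}m_0r^{1-n},\qquad F=q\,(r_0^{2-n}-r^{2-n}).$$
Here $r\ge\bar r$, where $\bar r=(2m_0)^{1/n}$ in Case I and $\bar r=r_0$ in Case II.

**Lemma 4.** *The functions $G,F$ are continuous on $[0,\infty)$ and smooth on $(0,\infty)$. The function $G$ is positive and increasing, $G(\sigma)=\kappa/(n-1)$, $F(0)=0$, and $0\le F'\le1$. As $s\to\infty$,*
$$G=s+\Big(\frac{m_0}{n-1}+o(1)\Big)s^{1-n},\qquad G'\to1,\qquad c\epsilon+\bar cF\to\Phi.\tag{7}$$
*For all $s>0$ and $e\in\mathbb R$,*
$$2(n-1)\frac Gs(G'-eF')-(n-2)(G'-eF')^2+(n-2)e^2\ \ge\ n.\tag{8}$$

*Proof.* Write $s^2=B(z)$ with $z=r^{2-n}$. Then $B''\ge2q^2$. At $r=\bar r$ we have $B=0$ and $B'<0$; in Case II this holds because $d(s^2)/dr=2\kappa$ there. Hence $B'<0$ for $r\ge\bar r$, and $s$ increases from $0$ to $\infty$ with $r$.

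Since $(B'^2-4q^2B)'=2B'(B''-2q^2)\le0$, we get $B'^2\ge4q^2B$ for $r\ge\bar r$. Thus $|ds/dz|\ge q$, which gives $0\le F'\le1$. At $r=r_0$ we have $s=\sigma$ and $G=\kappa/(n-1)$. The other statements preceding (8) follow directly from the definitions.

Let a dot denote $d/dr$, and put $e_0=qr^{1-n}$. Differentiation gives
$$\dot F=(n-2)e_0,\qquad G'-e_0F'=\frac sr,\qquad(n-1)G=s\dot s+(n-2)\frac{s^2}r.$$
The left side of (8) is quadratic in $e$. Its derivative at $e_0$ is $-2F'\dot s+2(n-2)e_0=0$. Its value at $e_0$ is
$$2(n-1)G/r-(n-2)s^2/r^2+(n-2)e_0^2=n.$$
It therefore equals $n+(n-2)(1-F'^2)(e-e_0)^2$. ∎

## 3. The nonlinear Witten identity

Let $\mathbb S$ be the sum of two copies of the complex spinor bundle. For an orthonormal frame $e_1,\dots,e_n$, put $\Gamma_j=\operatorname{diag}(ie_j\cdot,\,-ie_j\cdot)$. Let $\Gamma_0$ interchange the two copies. These operators are Hermitian and compatible with the connection, and
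$$\Gamma_a\Gamma_b+\Gamma_b\Gamma_a=2\delta_{ab},\qquad 0\le a,b\le n.$$
We sum over repeated indices, and $\langle\,,\rangle$ denotes the real inner product. Put
$$D=\Gamma_j\nabla_j,\quad N=|\psi|^2,\quad U=\langle\psi,\Gamma_0\psi\rangle,\quad\beta_j=\langle\psi,\Gamma_j\psi\rangle,\quad t=|\beta|,\quad\hat\beta=\beta/t.$$
The vector $\xi=Ue_0+\beta\in\mathbb R\oplus TM$ satisfies $|\xi|\le N$.

On a compact domain with outward normal $\nu$, the Lichnerowicz formula reads
$$\int\Big(|\nabla\psi|^2-|D\psi|^2+\frac R4N\Big)=\int_{\partial}\Big(\langle\psi,\mathcal D\psi\rangle-\frac H2N\Big).\tag{9}$$
Here $\mathcal D=-\Gamma_\nu\Gamma_A\nabla^\partial_A$, the index $A$ is tangential, and $\nabla^\partial$ is the intrinsic connection of the boundary. The operator $\mathcal D$ is self-adjoint and anticommutes with $\Gamma_\nu$.

For any real matrix $P_{ja}$ with $1\le j\le n$ and $0\le a\le n$, put
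$$\eta_j=P_{ja}\Gamma_a\psi,\qquad\zeta=\Gamma_j\eta_j,\qquad T_j=\nabla_j\psi+\tfrac{n-1}2\eta_j-\tfrac12\Gamma_j\zeta.$$
Then $P_{ja}\nabla_j\xi_a=2\langle\eta_j,\nabla_j\psi\rangle$. If $D\psi=\frac12\zeta$, expanding $|T|^2$ gives
$$|\nabla\psi|^2-|D\psi|^2+\tfrac{n-1}2P_{ja}\nabla_j\xi_a=|T|^2+\tfrac{n-1}4\left(|\zeta|^2-(n-1)|\eta|^2\right).\tag{10}$$

We will take $P=\partial Z/\partial\xi$ for a vector field $Z$. To define $Z$, fix $0<\lambda\le\delta<\frac12$ and three smooth functions:

* $\varphi$ is bounded and 1-Lipschitz on $\mathbb R$, with $\varphi(U)=U-1$ on $[0,2]$.
* $\tau_1:[0,\infty)\to[0,1]$ is concave and linear near $0$, with $\tau_1(0)=0$ and $\tau_1=1$ on $[1,\infty)$.
* $\chi_1$ equals $1-2\delta$ near $0$, vanishes on $[1,\infty)$, and satisfies $0\le-\chi_1'\le(1-\delta)\tau_1'$.

Write $\tau=\tau_1(t/\lambda)$ and $\chi=\chi_1(t/\lambda)$. Then $1-2\delta\le\tau+\chi\le1$. Given a vector $X$ with $|X|\le1$, define
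$$s=\sqrt{t^2+\sigma^2\varphi(U)^2+\delta^2},\qquad\Psi=cU+\bar c\,\big(F(s)-F(\delta)\big),$$
$$Z=G(s)\,(\tau\hat\beta+\chi X)-\Psi E,\qquad P_{ja}=\frac{\partial Z_j}{\partial\xi_a}.\tag{11}$$
The field $Z$ is smooth in $\xi$, and $P$ is bounded when $E$ is. Since $F=0$ in Case I and $\sigma=0$ in Case II,
$$|\Psi|\le c|U|+\bar ct\le N.\tag{12}$$

**Lemma 5.** *Fix $\delta$ and a bound for $|E|$. If $\lambda$ is small enough, then*
$$|\zeta|^2-(n-1)|\eta|^2\ge\big(n-(n-2)|E|^2\big)N$$
*for all $\psi$ and all $|X|\le1$. If $E=0$, then also $\operatorname{tr}P:=P_{jj}$ has a positive lower bound.*

*Proof.* We treat the argument $\xi$ of $P$ as independent of $\psi$. By continuity we may then assume $t>0$. Let $Z_t,Z_U$ be the partial derivatives at fixed $\hat\beta$, and let $\perp$ denote the part orthogonal to $\hat\beta$. Then
$$P=k\,(I-\hat\beta\otimes\hat\beta)+Z_t\otimes\hat\beta+Z_U\otimes e_0,\qquad k=G\tau/t.$$
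We have $|\eta|^2=|P|^2N$ and $\zeta=(\operatorname{tr}P+\Omega)\psi$, where
$$\Omega=\Gamma(Z_t^\perp)\Gamma(\hat\beta)+\Gamma(Z_U)\Gamma_0$$
is skew-Hermitian. The operator $-\Omega^2$ equals $|Z_t^\perp|^2+|Z_U|^2$ plus Clifford multiplication by a simple 4-vector of norm $2|Z_t^\perp\wedge Z_U^\perp|$. Hence $|\zeta|^2-(n-1)|\eta|^2\ge\Lambda N$, where
$$\Lambda=2(n-1)k\langle Z_t,\hat\beta\rangle-(n-2)\big(|Z_t|^2+|Z_U|^2\big)-2|Z_t^\perp\wedge Z_U^\perp|.$$

*Without the cutoffs.* Let $\Lambda_0$ be the value of $\Lambda$ when $\tau\equiv1$ and $\chi\equiv0$. With $v=G'\hat\beta-\bar cF'E$, we then have
$$Z_t=\frac tsv,\qquad Z_U=\frac{\sigma^2\varphi\varphi'}sv-cE.$$
Both perpendicular parts are multiples of $E^\perp$, so the wedge term vanishes.

In Case II put $e=\bar c\langle E,\hat\beta\rangle$. Since $\sigma=0$ and $|F'|\le1$,
$$|Z_t|^2+|Z_U|^2\le|v|^2+c^2|E|^2\le(G'-eF')^2-e^2+|E|^2.$$
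In Case I put $e=0$. Since $F=0$ and $\sigma^2+c^2=1$, Cauchy–Schwarz gives $|Z_U|^2\le G'^2\sigma^2\varphi^2/s^2+|E|^2$. Thus $|Z_t|^2+|Z_U|^2\le G'^2+|E|^2$, which is the same bound.

In both cases $k\langle Z_t,\hat\beta\rangle=\frac Gs(G'-eF')$. So (8) gives $\Lambda_0\ge n-(n-2)|E|^2$.

*With the cutoffs.* It remains to show $\Lambda\ge\Lambda_0$ for $t<\lambda$. Constants $C$ below do not depend on $\lambda$.

Now $v$ is replaced by $G'(\tau\hat\beta+\chi X)-\bar cF'E$, which changes it by $O(1-\tau)$. In addition $Z_t$ acquires the term
$$w=y\,(\hat\beta-X'),\qquad y=G\,\frac{d\tau}{dt},\qquad|X'|\le1-\delta.$$
We have $\langle w,\hat\beta\rangle\ge\delta y$ and $|w|^2\le2y\langle w,\hat\beta\rangle$. Concavity of $\tau_1$ gives
$$y\le k,\qquad k\ge G(0)/\lambda,\qquad1-\tau\le\lambda\,\frac{d\tau}{dt}\le Cy.$$
Therefore $2(n-1)k\langle w,\hat\beta\rangle-(n-2)|w|^2\ge2\delta ky$.

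The quantities $v$, $Z_U$ and $kt/s=\tau G/s$ are bounded, so all other changes in $\Lambda$ are at most $Cy+C(1-\tau)$. Hence $\Lambda\ge\Lambda_0+(2\delta k-C)y\ge\Lambda_0$ for small $\lambda$.

Finally let $E=0$. For $t\ge\lambda$ we have $\operatorname{tr}P\ge(n-1)G/s$, which has a positive lower bound. For $t<\lambda$ we have $\operatorname{tr}P\ge(n-1)G(0)/\lambda-C$. ∎

## 4. Proof of Theorem 2

### The double

Fix a large $\rho$. Let $W$ be the double of $M_\rho$ across $\Sigma$. Its boundary consists of two copies $S,S'$ of $S_\rho$. We double because $E$ is small on $S'$, while it may be large on $\Sigma$. If $\Sigma=\emptyset$, take $W=M_\rho$, $S'=\emptyset$ and $X=0$ below.

In this section $\nu$ is the outward normal of each half. On the second half we use $-E$ and $-\Gamma_a$ in place of $E$ and $\Gamma_a$. An $H^1$ spinor on $W$ is a pair $(\psi,\psi')$ of $H^1$ spinors on the halves with $\psi'=\Gamma_\nu\psi$ along $\Sigma$. Then $N,U,t$ agree on the two sides of $\Sigma$, while $\beta_\nu$, $E_\nu$ and $\int_\Sigma\langle\psi,\mathcal D\psi\rangle$ have opposite signs.

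### A maximal flow

We use max-flow–min-cut duality. For $f\in W^{1,1}(W)$ and $b\in\mathbb R$, we claim that
$$\int_W|\nabla f|+\int_S|f|+\int_{S'}|f-b|\ge A|b|.$$
Indeed, let $f_1,f_2$ be the restrictions of $f$ to the halves. The function $b+f_1-f_2$ on $M_\rho$ equals $b$ on $\Sigma$. Extend it by zero to $M$ and apply the coarea formula.

Thus the functional $(\nabla f,f|_S,f|_{S'}-b)\mapsto Ab$ has norm at most one on a subspace of $L^1$. By Hahn–Banach there are a measurable vector field $X$ on $W$ and a function $X_\nu$ on $\partial W$ such that
$$|X|\le1,\quad|X_\nu|\le1,\quad\int_W\langle X,\nabla f\rangle=\int_{\partial W}fX_\nu\ \text{ for all }f,\quad\int_{S'}X_\nu=-A.\tag{13}$$
We use this $X$ in (11).

### The boundary value problem

On $\partial W$ write $\psi=\psi_++\psi_-$, with $\Gamma_\nu\psi_\pm=\pm\psi_\pm$. The $+$ bundle is a sum of spinor bundles of the boundary. Its Clifford multiplication is $\Gamma_0\Gamma_A$, and its Dirac operator is $\Gamma_0\mathcal D$.

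Take a Killing spinor on $(Y,\rho^2h)$ if $\epsilon=1$, or a parallel spinor if $\epsilon=0$. Transplant it isometrically to $(Y,\rho^2h_\rho)$. With $V=\sqrt{\rho^2+\epsilon}$, this gives $\phi=\phi_+$ on $S$ with
$$|\phi|^2=\frac{V+\rho}2,\qquad\mathcal D\phi=\frac{(n-1)\epsilon}{2\rho}\Gamma_0\phi+O(\rho^{-n-1})|\phi|.$$
Take $\delta\le\rho^{-n}$, and then $\lambda$ as in Lemma 5. Consider the semilinear problem
$$D\psi=\tfrac12\zeta(\psi)\ \text{ in }W,\qquad\psi_+=\phi\ \text{ on }S,\qquad\psi_+=0\ \text{ on }S'.\tag{14}$$

On $S$ put $u=2|\phi||\psi_-|$ and $d=(u^2-2\epsilon U+\epsilon)^{1/2}$. Since $|U|\le u$, we have $|U-\epsilon|\le d$ and $|u-\epsilon|\le d$. From $N=|\phi|^2+|\psi_-|^2$ and $\beta_\nu=|\phi|^2-|\psi_-|^2$ we get
$$N-V=\rho-\beta_\nu=\frac{u^2-\epsilon}{2(V+\rho)},\qquad\frac{\epsilon U-VN}\rho+\beta_\nu=-\frac{d^2}{2\rho}.\tag{15}$$

**Lemma 6.** *There is $c_0>0$ such that, for large $\rho$, every $H^1$ solution of (14) satisfies*
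$$\frac2{n-1}\int_W|T|^2+\frac{c_0}\rho\int_Sd^2\le\omega\Big(m+\frac{m_0}{n-1}-\Phi Q\Big)-\frac{\kappa A}{n-1}+o(1)+|S|\,o_\delta(1).$$
*Here $o(1)\to0$ as $\rho\to\infty$, and $o_\delta(1)\to0$ as $\delta\to0$. Each is uniform in $\psi$ and the other parameters.*

*Proof.* The bilinear $\xi$ lies in $W^{1,1}$ on each half, and the coefficients in (11) have bounded derivatives in $\xi$. By (13), the divergence theorem applies to $Z$, with
$$\operatorname{div}Z=P_{ja}\nabla_j\xi_a-\Psi\operatorname{div}E.$$
Combine (9) and (10) with Lemma 5, (1) and (12). Along $\Sigma$ the mean curvature terms are nonpositive and all other terms cancel. We obtain
$$\frac2{n-1}\int_W|T|^2\le\int_{S\cup S'}\mathcal B,\qquad\mathcal B=\frac2{n-1}\langle\psi,\mathcal D\psi\rangle-\frac H{n-1}N+Z_\nu.$$

*The boundary $S'$.* Here $U=0$, $\beta=-N\nu$, and the $\mathcal D$ term vanishes. So
$$\mathcal B=-\frac H{n-1}N-\Psi E_\nu+G(s)(-\tau+\chi X_\nu).$$
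The first two terms have nonpositive sum, by (2), (12) and the decay of $E$.

If $t\ge\lambda$, the last term is $-G(s)\le-G(\sigma)\le G(\sigma)X_\nu$. If $t<\lambda$, then $G(s)=G(\sigma)+o_\delta(1)$ and
$$-\tau+\chi X_\nu\le(\tau+\chi)X_\nu\le X_\nu+2\delta.$$
By (13) and Lemma 4,
$$\int_{S'}\mathcal B\le-\frac{\kappa A}{n-1}+|S|\,o_\delta(1).$$

*The boundary $S$.* Here $\int\langle\psi,\mathcal D\psi\rangle=2\int\langle\psi_-,\mathcal D\phi\rangle$ and $U=2\langle\psi_-,\Gamma_0\phi\rangle$. By (2) and (15), $\int_S\mathcal B=\int_S\mathcal B'$, where
$$\mathcal B'=-\frac{d^2}{2\rho}+(\mathfrak m+o(1))\rho^{-n}N+\big[G(\tau\hat\beta_\nu+\chi X_\nu)-\beta_\nu\big]-\Psi E_\nu+O(\rho^{-n-1})(1+d).$$
We claim that, whatever the value of $\psi_-$,
$$\mathcal B'\le\Big(\mathfrak m+\frac{m_0}{n-1}+o(1)\Big)\rho^{1-n}-\Phi E_\nu-\frac{c_0d^2}\rho,\qquad c_0=\frac{1-\sigma^2}4.\tag{16}$$

Suppose first that $d^2\ge\rho^{3/2}$. The bracket is uniformly bounded because $G(s)-t$ is. Also $|\Psi|\le N\le C(\rho+d^2/\rho)$. Thus $\mathcal B'=-(\frac12+o(1))d^2/\rho$, and (16) follows.

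Suppose next that $d^2\le\rho^{3/2}$. By (15), each of $N,\beta_\nu,t,s$ equals $\rho(1+o(1))$. In particular $\tau=1$ and $\chi=0$. By (7), the bracket is
$$\frac{\beta_\nu}t(G-t)\le(G-s)+(s-t)\le\Big(\frac{m_0}{n-1}+o(1)\Big)\rho^{1-n}+(\sigma^2+o(1))\frac{d^2}{2\rho}.$$
Also $\Psi=\Phi+c(U-\epsilon)+o(1)$, so
$$-\Psi E_\nu\le-\Phi E_\nu+o(\rho^{1-n})+C\rho^{1-n}d.$$
Finally $C\rho^{1-n}d\le c_0d^2/(2\rho)+C'\rho^{3-2n}$, and $\rho^{3-2n}=o(\rho^{1-n})$. This proves (16). Integrating it over $S$ finishes the proof. ∎

**Lemma 7.** *For large $\rho$, problem (14) has an $H^1$ solution.*

*Proof.* Regard (14) as a system for the pair $(\psi,\psi')$ on $M_\rho$. Each homogeneous boundary condition, including the one on $\Sigma$, is an eigenbundle of a Hermitian involution anticommuting with $\mathcal D$. These conditions are therefore elliptic [2, §7].

The identity $\operatorname{div}\beta=2\langle\psi,D\psi\rangle$ shows that $D-\frac n2$ is injective under $\psi_+|_{\partial W}=0$. It also shows that the adjoint $-D-\frac n2$ is injective under the adjoint condition $\psi_-|_{\partial W}=0$. So $D-\frac n2$, with these conditions, is an isomorphism from $H^1$ to $L^2$.

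For $\psi\in L^2$, let $\mathcal K\psi$ solve
$$\big(D-\tfrac n2\big)\mathcal K\psi=\tfrac12\zeta(\psi)-\tfrac n2\psi$$
with the boundary values in (14). Since $P$ is bounded and continuous in $\xi$, the map $\mathcal K$ is continuous and compact on $L^2$.

We deform $\mathcal K$ in two stages. First replace $E$ by $\theta E$, with $\theta$ going from $1$ to $0$. Then deform $P$ linearly to $P_{ja}=\delta_{ja}$, for which $\mathcal K$ is constant. By Leray–Schauder degree theory, it suffices to bound all fixed points in $L^2$.

*First stage.* The data $(g,\theta E)$ satisfy (1), and Lemma 6 holds uniformly in $\theta$. So $\|T\|_{L^2(W)}$ and $\|\psi\|_{L^2(S)}$ are bounded. Moreover $|\nabla\psi|\le|T|+C|\psi|$.

Suppose a sequence of fixed points had $\|\psi\|_{L^2}\to\infty$. A subsequence of the functions $|\psi|/\|\psi\|_{L^2}$ would converge weakly in $H^1$ and strongly in $L^2$ to some $f\ge0$ with
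$$\|f\|_{L^2}=1,\qquad f|_S=0,\qquad|\nabla f|\le Cf.$$
For every $b>0$, the function $\log(f+b)$ is then $C$-Lipschitz and equals $\log b$ on $S$. Since $W$ is connected, letting $b\to0$ gives $f=0$, a contradiction.

*Second stage.* Here $\operatorname{div}\beta=(\operatorname{tr}P)N\ge c_1N$ for some $c_1>0$, by Lemma 5. Hence
$$c_1\int_WN\le\int_{\partial W}\beta_\nu\le\int_S|\phi|^2.\qquad∎$$

Apply Lemma 6 to the solution from Lemma 7. Let $\delta\to0$ and then $\rho\to\infty$. This gives
$$m-\frac{\kappa a^{n-1}}{n-1}-\Phi Q\ge-\frac{m_0}{n-1},$$
which is (4). Theorem 2 is proved. ∎

## 5. Proof of Theorem 3

This section is independent of §§2–4, and auxiliary letters are reused. For data $(g,K,E)$ put
$$2\mu=R+(\operatorname{tr}K)^2-|K|^2-(n-1)(n-2)|E|^2,\qquad J=\operatorname{div}\big(K-(\operatorname{tr}K)g\big).$$
We use the following special case of the main inequality of [21] for $n=3$, and of [22] together with the neutral theorem quoted there for $n\ge4$.

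**Theorem AF.** *Let $(M^n,g,K,E)$ be smooth, connected, oriented and complete, with nonempty compact boundary $\Sigma$ and one Euclidean end. On the end assume $g-g_{\rm eucl}=O_2(r^{2-n})$ and $K,E=O_1(r^{1-n})$. Assume that $\mu\ge|J|$, $\mu\in L^1$, $\operatorname{div}E=0$, and $H-\operatorname{tr}_\Sigma K\le0$ on $\Sigma$, and that the ADM energy $\mathcal E$ and momentum exist. With $a$ and $Q$ defined as in §1,*
$$\mathcal E\ge\inf_{r\ge a}\tfrac12\left(r^{n-2}+Q^2r^{2-n}\right).$$

We trade the cosmological constant for a tensor $K$ that lowers the energy by $a^n/2$. The use of a divergence-free stress tensor for this purpose, followed by an asymptotically flat attachment, appears in [23] for $n=3$ without charge. Our attachment adapts the constructions of Bartnik [3] and Shi–Tam [25].

Fix $0<a'<a$ and $\eta>0$. Below, $o(1)$ refers to $\rho\to\infty$.

### Step 1. A scalar equation

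For $0\le x<1$ put
$$k=\big(1-x^{n/(n-1)}\big)^{1/2},\qquad p=x^{1/(n-1)}/k.$$
Then $p$ increases from $0$ to $\infty$, and
$$\frac{dk}{dx}=-\frac n{2(n-1)}p,\qquad k(k+px)=1,\qquad xp\ge p-1.\tag{17}$$
Modify $p$ on $[0,\rho^{-n}]$ so that it is smooth and linear near $0$, keeping $x^{-1/(n-1)}p$ positive and nondecreasing for $x>0$. Redefine $k$ there by the first equation in (17). On that interval $k=1+o(\rho^{-n})$, so the second equation holds up to $o(\rho^{-n})$. The third relation still holds.

For a function $f$, define $x$ by $p(x)=|\nabla f|$, and put $e=\nabla f/|\nabla f|$ and $X=xe$. For $L>0$ we solve
$$\operatorname{div}X=0\ \text{ in }M_\rho,\qquad f|_\Sigma=0,\qquad f|_{S_\rho}=L.\tag{18}$$
This is a smooth quasilinear elliptic equation, and $0\le f\le L$. By the standard theory [28, Chapters 11 and 13], an a priori gradient bound gives a smooth solution.

Where $\nabla f\ne0$, the equation reads
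$$pH+\ell\,\nabla^2f(e,e)=0,$$
where $H$ is the mean curvature of the level set and $\ell=d\log x/d\log p$. We have $0<\ell\le n-1$, and $\ell\ge1/(2p^2)$ for $p\ge1$.

*Near $\Sigma$.* The hypersurface at distance $z$ from $\Sigma$ has $H\le Cz$. So for small $b>0$ and large $B$, the function $b\log(1+Bz)$ is an upper barrier on $0\le z\le b/2$.

*In the end.* By (2), $S_r$ has $H\ge n-1$ for large $r$. So every increasing affine function of $-e^{-\operatorname{arsinh}r}$ is a subsolution there. Comparison gives
$$f\ge L(1-C/r)\ \text{ in the end},\qquad|\nabla f|\le CL/\rho\ \text{ on }S_\rho,\tag{19}$$
with $C$ independent of $L$ and of large $\rho$.

*In the interior.* Suppose $\log k-Bf$ has an interior minimum at which $k\le\frac12$. Let primes denote derivatives along $e$. The equation says $H=-(\log x)'$. At the minimum, $1/p$ is minimal on its level set, so
$$-(\log x)''=H'=-|\mathrm{II}|^2-\operatorname{Ric}(e,e)-p\,\Delta_{\rm level}(1/p)\le|\operatorname{Ric}|.$$
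On the other hand, $k'=Bkp$ and $k''\ge B(kp)'$ at this point, where $kp=(1-k^2)^{1/n}$. These give $(k^2)''\ge k'^2$, and then
$$-(\log x)''\ge\tfrac{n-1}nk'^2\ge B^2/2.$$
This is impossible for large $B$. Hence $k$ has a positive lower bound, and (18) is solvable.

Let $\mathcal F=\int_{S_\rho}x$ be the flux of $X$. Integration by parts gives $L\mathcal F=\int xp$. By (17), (19) and the coarea formula on a fixed region $M_{r_2}$,
$$\mathcal F\ge A(1-C/r_2)-\operatorname{Vol}(M_{r_2})/L.$$
Fix $r_2$ and then $L$ so that $\mathcal F>\omega a'^{\,n-1}$ for all large $\rho$. By (19), $x=O(\rho^{1-n})$ on $S_\rho$.

### Step 2. The tensor $K$

Put $K=kg+\frac n2\,df\otimes X^\flat$. This is a smooth symmetric tensor. By (17),
$$(\operatorname{tr}K)^2-|K|^2=n(n-1)k(k+px),\qquad J=\tfrac n2(\operatorname{div}X)\,df=0.$$
Multiply $K$ by a constant $1+o(\rho^{-n})$ so that $\mu>0$ on $M_\rho$. On $\Sigma$ we have $H-\operatorname{tr}_\Sigma K<0$.

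Now rescale all lengths by $1/\rho$, and put $\varepsilon=\rho^{2-n}$ and $\vartheta=\operatorname{arsinh}\rho$. On $S=S_\rho$ the mixed components of $K$ vanish. By (2), the expansions $\theta^{\rm in}_\pm=H\pm\operatorname{tr}_SK$ satisfy
$$e^{-\vartheta}\theta_+^{\rm in}=(n-1)(1+o(\varepsilon)),\qquad e^{\vartheta}\theta^{\rm in}_-=(n-1)(1-2\varepsilon\mathfrak m').$$
The second equation defines a smooth function
$$\mathfrak m'=\mathfrak m-\tfrac12(\rho^{n-1}x)^{n/(n-1)}+o(1),$$
which is bounded independently of $\rho$. By Hölder's inequality, its average is at most $m-a'^{\,n}/2+o(1)$.

### Step 3. An asymptotically flat exterior

On $[1,\infty)\times Y$ let $\gamma_r=r^2\big(h+\chi(r)(h_\rho-h)\big)$, where the cutoff $\chi$ equals $1$ at $r=1$ and $0$ for $r\ge2$. Let $R_0$ be the scalar curvature of $dr^2+\gamma_r$, and $H_0$ the mean curvature of its slices. The quantities $R_0$, $H_0$ and $R_{\gamma_r}$ differ from their Euclidean values by $O(\rho^{-n})$, and only for $r\le2$.

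The metric $g^{\rm out}=e^ydr^2+\gamma_r$ satisfies
$$e^yR=(e^y-1)R_{\gamma_r}+R_0+H_0\partial_ry-\Delta_{\gamma_r}e^y+\tfrac12e^y|\nabla^{\gamma_r}y|^2.$$
Take $y=2\varepsilon r^{2-n}u$, where $u$ solves
$$2\varepsilon r^{2-n}H_0\,\partial_ru=\Delta_{\gamma_r}e^y+\varepsilon\rho^{-1/2}r^{-n-1/2},\qquad u|_{r=1}=\mathfrak m'+\eta.$$
The maximum principle bounds $u$ independently of $\rho$. In the time variable $\log r$, the equation is then uniformly parabolic, with principal part in divergence form. Hölder and Schauder estimates give a global smooth solution whose derivatives in $\log r$ and along $Y$ are bounded for each fixed $\rho$.

Thus $g^{\rm out}$ is asymptotically flat of order $n-2$. Its ADM energy is $\varepsilon$ times the limit of the average of $u$. Integrating the equation gives
$$\mathcal E\le\varepsilon\left(m-a'^{\,n}/2+\eta+o(1)\right).\tag{20}$$

Let $\nu$ be the unit normal of the slices. Define
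$$K-(\operatorname{tr}K)g=-\Pi\,\nu\otimes\nu,\qquad E=E_\nu\nu,$$
where $\Pi\,dA_{\gamma_r}$ and $E_\nu\,dA_{\gamma_r}$ are independent of $r$. At $r=1$, take $\Pi=(n-1)\varepsilon\mathfrak m'$ and let $E_\nu$ equal its interior value. Then $\operatorname{div}E=0$ and $2|J|=|\Pi|\,|\nabla^{\gamma_r}y|$. Both $K$ and $E$ are $O(\varepsilon r^{1-n})$.

Using $e^y-1\ge y$, we get for large $\rho$
$$2(\mu-|J|)\ge\tfrac12\varepsilon\rho^{-1/2}r^{-n-1/2}-C\varepsilon^2r^{2-2n}-C\rho^{-n}\mathbf 1_{r\le2}>0.$$
Also $\mu=O(r^{-n-1/2})$ is integrable, and the ADM momentum exists.

At $r=1$, the mixed components of $K$ vanish, $\operatorname{tr}_SK=\Pi$, and $H=(n-1)\big(1-\varepsilon(\mathfrak m'+\eta)+o(\varepsilon)\big)$. Hence for large $\rho$,
$$e^{\pm\vartheta}\theta_\pm^{\rm out}<\theta_\pm^{\rm in}.\tag{21}$$

### Step 4. Smoothing the junction

Fix such a $\rho$. Join the two pieces in Gaussian coordinates $g=dz^2+\gamma(z)$, with $S=\{z=0\}$.

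First make the closed form $\iota_Edv$ smooth. Pull it back by a map $z\mapsto\tilde z(z)$ that is zero near $0$, is the identity outside a short interval, and has derivative between $0$ and a number close to $1$. This increases $|E|$ by an arbitrarily small amount, so $\mu>|J|$ persists. Keep this form fixed from now on.

Write $K_{zz}$ for the normal component of $K$, $\varpi$ for its mixed part, and $\theta_\pm$ for the expansions of the slices. The Gauss and Codazzi equations give
$$\mu\pm J(\partial_z)=-\partial_z\theta_\pm\pm K_{zz}\theta_\pm+\cdots,\qquad J^{\rm tan}=\partial_z\varpi-d^{\,S}K_{zz}+\cdots.\tag{22}$$
The omitted terms involve none of $K_{zz}$, $\partial_zK$ and $\partial_z^2\gamma$.

Extend both pairs $(g,K)$ smoothly across $z=0$. Let $\tau(z)=\tau_1(z/\delta)$, where $\tau_1$ rises smoothly from $0$ to $1$ on $[-1,1]$, with $\tau_1'>0$ on $(-1,1)$. Starting from the interior data at $z=-\delta$, define
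$$\partial_z\gamma=(1-\tau)\partial_z\gamma^{\rm in}+\tau\,\partial_z\gamma^{\rm out}+\alpha_1(\tau)\gamma_S,$$
$$K=(1-\tau)K^{\rm in}+\tau K^{\rm out}+\alpha_2(\tau)\gamma_S-\vartheta\,\tau'\,dz^2.$$
Here $\gamma_S$ is the common metric on $S$. The functions $\alpha_1,\alpha_2$ on $[0,1]\times S$ are chosen so that, with the original data frozen at $z=0$, the expansions equal
$$e^{\mp\vartheta\tau}\left[(1-\tau)\theta_\pm^{\rm in}+\tau e^{\pm\vartheta}\theta_\pm^{\rm out}\right].$$
They vanish at $\tau=0$ and $\tau=1$.

By (22), on $|z|\le\delta$,
$$(\mu,J)=\tau'\,\big(\mathbf v(\tau)+O(\delta)\big)+\mathbf w(\tau)+O(\delta).$$
The vector $\mathbf v$ has no tangential part, and its null components are $e^{\mp\vartheta\tau}(\theta^{\rm in}_\pm-e^{\pm\vartheta}\theta_\pm^{\rm out})$. By (21), it lies in the open convex cone $\{\mu>|J|\}$.

The vector $\mathbf w$ is continuous, and at $\tau=0,1$ it equals the interior and exterior values of $(\mu,J)$. So it lies in the cone for $\tau$ near $0$ or $1$. For the remaining $\tau$ we have $\tau'\ge c/\delta$, and the first term dominates. Hence $\mu>|J|$ for small $\delta$.

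For $z\ge\delta$, the tensor $\gamma-\gamma^{\rm out}$ is independent of $z$ and is $O(\delta)$ in $C^2$. Cutting it off over a fixed interval preserves $\mu>|J|$. We now have smooth data satisfying the hypotheses of Theorem AF.

### Conclusion

Undo the rescaling. The charge of the new data is $Q$.

Extend the flux form of $X$ radially to the exterior. Before smoothing, this form is weakly closed, has norm at most one, and has flux $\mathcal F$. So every enclosing hypersurface has area at least $\mathcal F>\omega a'^{\,n-1}$. Smoothing changes the metric by $O(\delta)$, so the enclosing area remains at least $\omega a'^{\,n-1}$.

Theorem AF and (20) give
$$m-\tfrac12a'^{\,n}+\eta+o(1)\ge\inf_{r\ge a'}\tfrac12\left(r^{n-2}+Q^2r^{2-n}\right).$$
Let $\rho\to\infty$, then $\eta\to0$ and $a'\to a$. ∎

## References

1. L. Ambrozio, *On perturbations of the Schwarzschild anti-de Sitter spaces of positive mass*, arXiv:1402.4317.
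2. C. Bär, W. Ballmann, *Boundary value problems for elliptic differential operators of first order*, Surv. Differ. Geom. 17 (2012).
3. R. Bartnik, *Quasi-spherical metrics and prescribed scalar curvature*, J. Differential Geom. 37 (1993).
4. Y. Bi, J. Zhu, *Riemannian Penrose inequality in all dimensions*, arXiv:2605.00680.
5. H. Bray, *Proof of the Riemannian Penrose inequality using the positive mass theorem*, J. Differential Geom. 59 (2001).
6. H. Bray, D. Lee, *On the Riemannian Penrose inequality in dimensions less than eight*, Duke Math. J. 148 (2009).
7. D. Chen, H. Li, T. Zhou, *A Penrose type inequality for graphs over Reissner–Nordström–anti-deSitter manifold*, arXiv:1710.02340.
8. M. Dahl, R. Gicquaud, A. Sakovich, *Penrose type inequalities for asymptotically hyperbolic graphs*, arXiv:1201.3321.
9. L. L. de Lima, F. Girão, *An Alexandrov–Fenchel-type inequality in hyperbolic space with an application to a Penrose inequality*, Ann. Henri Poincaré 17 (2016); and *A Penrose inequality for asymptotically locally hyperbolic graphs*, preprint (2013).
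10. L. L. de Lima, F. Girão, W. Lozório, J. Silva, *Penrose inequalities and a positive mass theorem for charged black holes in higher dimension*, arXiv preprint (2014).
11. N. Engelhardt, G. Horowitz, *A holographic argument for the Penrose inequality in AdS*, arXiv:1903.00555.
12. G. Gibbons, *Some comments on gravitational entropy and the inverse mean curvature flow*, Class. Quantum Grav. 16 (1999).
13. G. Gibbons, S. Hawking, G. Horowitz, M. Perry, *Positive mass theorems for black holes*, Comm. Math. Phys. 88 (1983).
14. S. Hawking, D. Page, *Thermodynamics of black holes in anti-de Sitter space*, Comm. Math. Phys. 87 (1983).
15. M. Herzlich, *A Penrose-like inequality for the mass of Riemannian asymptotically flat manifolds*, Comm. Math. Phys. 188 (1997).
16. G. Huisken, T. Ilmanen, *The inverse mean curvature flow and the Riemannian Penrose inequality*, J. Differential Geom. 59 (2001).
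17. M. Khuri, G. Weinstein, S. Yamada, *Proof of the Riemannian Penrose inequality with charge for multiple black holes*, J. Differential Geom. 106 (2017).
18. H. Kunduri, J. Margalef-Bentabol, S. Muth, *The Penrose inequality in spherical symmetry with charge and in Gauss–Bonnet gravity*, arXiv:2409.07639.
19. D. Lee, A. Neves, *The Penrose inequality for asymptotically locally hyperbolic spaces with nonpositive mass*, Comm. Math. Phys. 339 (2015).
20. A. Neves, *Insufficient convergence of inverse mean curvature flow on asymptotically hyperbolic manifolds*, J. Differential Geom. 84 (2010).
21. OpenAI, *The spacetime Penrose inequality with charge and original-data rigidity*, preprint, October 2026, github.com/openai/math.
22. OpenAI, *A charged reduction of the spacetime Penrose inequality in spatial dimensions at least four*, preprint, October 2026, ibid.
23. OpenAI, *The Penrose inequality for maximal asymptotically hyperbolic initial data*; and *The nonmaximal anti-de Sitter Penrose inequality and original-data rigidity*, preprints, October 2026, ibid.
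24. S. Raulot, *Positive energy-momentum theorems for asymptotically AdS spin initial data sets with charge*, arXiv:2601.11728.
25. Y. Shi, L.-F. Tam, *Positive mass theorem and the boundary behaviors of compact manifolds with nonnegative scalar curvature*, J. Differential Geom. 62 (2002).
26. X. Wang, *The mass of asymptotically hyperbolic manifolds*, J. Differential Geom. 57 (2001).
27. E. Witten, *A new proof of the positive energy theorem*, Comm. Math. Phys. 80 (1981).
28. D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, Springer, 2001.
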